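# Indivisibility of Heegner cycles in quadratic twist families

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a cuspidal eigenform of level one, for example Ramanujan's $\Delta$. We prove that, for all but finitely many primes $\mathfrak p$, infinitely many quadratic twists of $G$ have a Bloch–Kato Selmer group of rank one generated by a Heegner cycle, and trivial $\mathfrak p$-primary Tate–Shafarevich group. No conjecture on Abel–Jacobi maps or heights is assumed. The proof shows that a theta lift is unimodular, by computing its determinant with the arithmetic Riemann–Roch theorem.

## 1. Introduction

Write $\mathbf e(x)=e^{2\pi ix}$. Let $G=\sum a_n\mathbf e(n\tau)$ be a normalized cuspidal eigenform of weight $2k+2$ for $\mathrm{SL}_2(\mathbb Z)$, and put $\sigma=(-1)^{k+1}$. Let $\mathcal D$ be the set of squarefree integers $d\equiv1\pmod 4$. For $d\in\mathcal D$, the twist $G\otimes\chi_d$ has root number $\sigma\operatorname{sgn}d$. Fix $d_0\in\mathcal D$ with $L(G,\chi_{d_0},k+1)\ne0$; one exists by [FH].

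For $d\in\mathcal D$ prime to $d_0$ and of sign $-\sigma$, the twisted Heegner cycle is
$$\mathcal Z_d=\sum_Q\chi_{d_0}(Q)\,\mathcal Z_Q .$$
Here $Q$ runs over the classes of positive definite binary forms of discriminant $dd_0$, $E_Q$ is the associated CM elliptic curve, and $\mathcal Z_Q$ is the Scholl projection of $(\text{graph of }\sqrt{dd_0})^k\subset E_Q^{2k}$. The cycle $\mathcal Z_d$ is homologically trivial on the Kuga–Sato variety, and Galois acts on it through $\chi_d$.

Let $\mathfrak p\mid p$ be a large prime of the coefficient field of $G$, with completed ring of integers $\mathcal O$. Let $T$ be the self-dual Galois lattice of $G$ over $\mathcal O$. The étale Abel–Jacobi map sends $\mathcal Z_d$ to a class
$$z_d\in H^1_f(\mathbb Q,T\otimes\chi_d).$$

### Previous results

In weight two, the theorems of Gross–Zagier, Kolyvagin, Bump–Friedberg–Hoffstein and Murty–Murty give infinitely many twists of rank one. Bruinier and Ono [BO] detect these twists by the coefficients of one form of half-integral weight. Alfes-Neumann and Schwagenscheidt [AS] developed their theta lift in the hope of a higher weight version; see also [ABS].

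In higher weight, Nekovář [N1] proved that the Selmer group has rank one *if* the Abel–Jacobi class is nonzero. Zhang's height formula [Zh] gives nontorsion cycles in the Chow group, and Du's preprint [Du] establishes their modularity there. Passing from the Chow group to the Selmer group requires injectivity of the Abel–Jacobi map, which is open and is usually assumed, as in [Vi].

Unconditional nonvanishing is known in anticyclotomic towers over a fixed field [CH, Bu], and in quadratic families at Eisenstein primes [Kr]. To my knowledge it was not known, even for $\Delta$, that for each large $p$ there is a single $d$ with $z_d\neq0$.

### New results

**Theorem A.** *For all but finitely many $\mathfrak p$ there are infinitely many pairwise coprime $d$ such that:*

1. *$z_d$ is nonzero modulo $\mathfrak p$;*
2. *$H^1_f(\mathbb Q,T\otimes\chi_d)$ is free of rank one on $z_d$, and the $\mathfrak p$-primary Bloch–Kato Tate–Shafarevich group of $G\otimes\chi_d$ is zero.*

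For $G=\Delta$ one may take $d_0=1$. Then $\mathcal Z_d$ is the classical Heegner cycle of $\mathbb Q(\sqrt d)$.

The twists are detected by the following mod $\mathfrak p$ analogue of the Bruinier–Ono theorem. Its main content is that the form is nonzero.

**Theorem B.** *For all but finitely many $\mathfrak p$ there exist a prime $q$ and a nonzero vector-valued cusp form $\bar h$ modulo $\mathfrak p$, of weight $k+\frac32$ and level $4q$, with these properties. It has the Hecke eigenvalues of $G$ away from $2q$. For every $d$ as above with $\chi_d(q)=-1$, its $d$-th coefficient is nonzero if and only if $z_d \bmod \mathfrak p$ is nonzero locally at $q$.*

We do not prove that $L'(G,\chi_d,k+1)\ne0$ for these $d$, nor the archimedean algebraicity criterion envisaged in [AS, ABS]. We treat only level one.

### Method

As in the Jochnowitz congruences of Bertolini–Darmon [BD], the reductions of the $z_d$ at a level-raising prime $q$ are the coefficients of a ternary theta series. The difficulty is to show that this series is nonzero modulo $\mathfrak p$; compare [Pr].

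We assemble the theta lifts of *all* newforms of level $q$ into one integral square matrix. Waldspurger's formulas express its determinant through Petersson determinants. Arithmetic Riemann–Roch converts these into values of Selberg zeta functions, and the zeta values cancel. So the determinant is a unit, and the lift cannot vanish modulo $\mathfrak p$.

The comparison of Selberg zeta functions under the Shimura correspondence goes back to Arakawa [Ar]. Freixas i Montplet earlier combined arithmetic Riemann–Roch with the Jacquet–Langlands correspondence.

**Conventions.** Throughout, $p>\max(73,2k+4)$, and $q\equiv1\pmod{24}$ is a prime with $p\nmid q(q^2-1)$. Let $\overline{\mathbb Z}_{(p)}$ be the integral closure of $\mathbb Z_{(p)}$ in $\mathbb C$. We write $x\sim y$ if $x/y$ is a unit of this ring. The Gram determinant of a lattice is denoted by $\operatorname{Gr}$.

## 2. Petersson determinants and Selberg zeta values

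Fix a weight $w>2$ in $\frac12\mathbb Z$, and let $\nu_\eta$ be the multiplier of the eta function. Call a unitary representation $\rho$ of $\mathrm{Mp}_2(\mathbb Z)$ *admissible of level $n$* if $\rho\otimes\nu_\eta^{-2w}$ factors through $\mathrm{SL}_2(\mathbb Z/n)/\pm1$ and this group has order prime to $p$.

Realize $\rho$ on a self-dual $\overline{\mathbb Z}_{(p)}$-lattice. Let $\operatorname{Gr}(\rho)$ be the Petersson Gram determinant of the forms in $S_w(\rho)$ with integral Fourier coefficients. Petersson products are not divided by the volume.

For $\gamma\in\mathrm{SL}_2(\mathbb Z)$ of trace $t>2$, let $\tilde\gamma$ be its lift lying on a one-parameter subgroup of $\mathrm{Mp}_2(\mathbb R)$. Let $l(\gamma)$ be the length of the underlying primitive geodesic. Define $N_t>1$ by $N_t^{1/2}+N_t^{-1/2}=t$. Summing over conjugacy classes, put
$$\mathcal A_\rho(t)=\sum_{\operatorname{tr}\gamma=t}l(\gamma)\operatorname{tr}\rho(\tilde\gamma),\qquad 
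\log Z(\rho,u)=-\sum_{t>2}\frac{\mathcal A_\rho(t)\,N_t^{-u}}{(1-N_t^{-1})\log N_t}\quad(u>1).$$
These quantities are real, by the symmetry $\gamma\mapsto\gamma^{-1}$. Define
$$\mathcal R(\rho)=\operatorname{Gr}(\rho)/Z(\rho,w/2)\in\mathbb R_{>0}/\!\sim .$$
This is multiplicative in direct sums, so it extends to rational combinations of admissible representations.

If $\rho$ is induced from a character $\nu$ of a subgroup containing the centre, it defines a hyperbolic orbifold $Y$ with a line bundle. Call the cusps and elliptic points of $Y$ its *ends*. The *type* of an end consists of its order ($2$, $3$ or $\infty$) and its local multiplier. The width of a cusp is not part of its type. By Riemann–Roch,
$$\dim S_w(\rho)=\tfrac{w-1}{4\pi}\operatorname{area}(Y)+\sum_{\text{ends}}(\text{a number depending only on }w\text{ and the type}).\tag{1}$$

**Lemma 2.1.** *Let $Y,Y'$ be finite disjoint unions of such orbifolds with multipliers. If they have the same area and the same number of ends of each type, then $\mathcal R(Y)\sim\mathcal R(Y')$.*

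*Proof.* **Step 1: smoothing.** Each component of the compactification $X$ of $Y$ is a quotient of $X(n)$ by a group of order prime to $p$. So $X$ has a smooth proper model over $\overline{\mathbb Z}_{(p)}$, on which the ends are disjoint sections.

Division by $\eta^{2w}$ identifies cusp forms with sections of an invertible eigensheaf of this tame cover. Write the sheaf as $K\otimes L$ via $f\mapsto f\,d\tau$, with $K$ the canonical bundle. Its integral sections are the forms with integral Fourier coefficients. The metric $|f|^2(\operatorname{Im}\tau)^{w-2}$ on $L$ induces the Petersson norm.

In the standard coordinate $z$ at an end, this metric is $e^{-\varphi}$ with $\varphi$ radial, increasing and strictly subharmonic. Inside $|z|<\varepsilon$, replace $\varphi$ by a regularized maximum of $\varphi$ and a suitable $c+c'|z|^2$ with $c'>0$. Do this identically at ends of the same type.

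The resulting metric on $L$ is smooth with positive curvature. In particular $H^1(K\otimes L)=0$ on every fibre. Give $X$ the multiple of this curvature form which is the hyperbolic area form outside the $\varepsilon$-discs. The new Gram determinant $\operatorname{Gr}_\varepsilon$ tends to $\operatorname{Gr}(Y)$ by dominated convergence.

By Bochner–Kodaira, twice the Laplacian on $(0,1)$-forms with values in $K\otimes L$ is
$$\square_\varepsilon=\nabla^*\nabla+b,\qquad b=w/2-1>0,$$
acting on sections of $L$. By Gauss–Bonnet, $X$ and $X'$ have the same Euler characteristic, and $L$ and $L'$ have the same total degree.

**Step 2: arithmetic.** The isomorphism of Deligne and Gillet–Soulé [De, GS],
$$(\det H^0(K\otimes L))^{12}\cong\langle K,K\rangle\otimes\langle L,K\otimes L\rangle^{6},$$
is integral. It is an isometry for the Quillen metric, up to a universal constant raised to the Euler characteristic.

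As metrized $\mathbb Q$-line bundles, $K$ and $L$ have the form $\omega^a\otimes\bigotimes_PN_P$, with $a=2$ and $a=w-2$ respectively. Here $\omega$ is the Hodge bundle with its Petersson metric. The bundle $N_P$ is a rational multiple of the end $P$, with a metric that is trivial outside the $\varepsilon$-disc. The multiple and the metric depend only on $\varepsilon$ and the type of $P$.

These singular metrics are allowed in the intersection theory of Bost [Bo], so we may expand the pairings bilinearly. The term $\langle\omega,\omega\rangle$ is a power, proportional to the area, of the same pairing on the $j$-line. Distinct ends pair trivially. The other terms are powers of $\omega|_P$ and $\mathcal O(P)|_P$, with norms given by integrals over the disc at $P$.

At an elliptic point, $X$ is étale over the $j$-line and locally isometric to it for the hyperbolic metrics, so we may pull back integral generators. At a cusp of width $h$, generators are given by $z=\mathbf e(\tau/h)$ and the Tate differential. The latter has squared norm a constant times $-h\log|z|$. Thus $h$ enters only through a rational power of $h$, which is a unit. Hence
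$$\operatorname{Gr}_\varepsilon/\det\square_\varepsilon=v\cdot\operatorname{Gr}'_\varepsilon/\det\square'_\varepsilon\tag{2}$$
for a unit $v$ independent of $\varepsilon$.

**Step 3: the limit.** We use the conformally invariant Brownian loop measure of Lawler and Werner; see [WX] for surfaces. Fix a union $U$ of standard discs about the ends, containing the closed $\varepsilon$-discs and chosen identically for $X'$. Put $C=X\setminus U$.

By the Feynman–Kac–Itô formula, $\operatorname{Tr}e^{-t\square_\varepsilon}$ is $e^{-bt}$ times the integral of the holonomy over Brownian loops of duration $t$. Loops inside $U$ contribute equally for $X$ and $X'$. Let $I_\varepsilon(\delta)$ be the contribution of the loops meeting $C$ to $\int_\delta^\infty\operatorname{Tr}e^{-t\square_\varepsilon}\,dt/t$. The first two heat coefficients of $X$ and $X'$ agree, so
$$\log\det\square'_\varepsilon-\log\det\square_\varepsilon=\lim_{\delta\to0}\big(I_\varepsilon(\delta)-I'_\varepsilon(\delta)\big).$$

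Define $I_0(\delta)$ in the same way for the hyperbolic metric. Let $m(\varepsilon)$ be the mass of the loops meeting both $C$ and an $\varepsilon$-disc, weighted by $\exp(-b\cdot\text{time spent in }C)$. Only these loops contribute differently to $I_\varepsilon$ and $I_0$. Hence $|I_\varepsilon(\delta)-I_0(\delta)|\le2m(\varepsilon)$.

By conformal invariance, $m(\varepsilon)$ can be computed in one fixed smooth metric that is hyperbolic on $C$. There it is finite: short loops contribute $O(e^{-c/t})$, and long loops contribute at most $\operatorname{Tr}e^{-t(\Delta+b1_C)}$, which decays exponentially. This also shows that $I_0(\delta)$ converges absolutely. Almost no loop hits a given point, so $m(\varepsilon)\to0$.

Now split $I_0(\delta)$ by conjugacy classes of the orbifold group. A parabolic or elliptic class contributes its orbital integral minus the contribution of its loops inside $U$. This depends only on the type of the end and the power of its generator. The contribution of the identity depends only on the area and the types. All these terms cancel in $I_0-I_0'$.

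Every loop in a hyperbolic class meets $C$. For a class $\gamma$ of norm $N$, the orbital integral [He] is
$$\frac{\nu(\tilde\gamma)\,l(\gamma)}{N^{1/2}-N^{-1/2}}\cdot\frac{\exp\big(-t(w-1)^2/4-(\log N)^2/4t\big)}{\sqrt{4\pi t}}.$$
Integrating against $dt/t$ and summing over $\gamma$ gives $-\log Z(Y,w/2)$. Therefore $\det\square_\varepsilon/\det\square'_\varepsilon\to Z(Y,w/2)/Z(Y',w/2)$. Let $\varepsilon\to0$ in (2). ∎

Put $\Pi_q=\operatorname{Ind}_{\Gamma_0(q)}^{\mathrm{SL}_2(\mathbb Z)}1-2\cdot1$. Its character at an element $\gamma$ of trace $t$ is
$$\Pi_q(\gamma)=\Big(\frac{t^2-4}q\Big)-1+q\cdot 1_{\gamma\equiv\pm1\ (q)}.\tag{3}$$

**Proposition 2.2.** *Let $\rho$ be a rational combination of admissible representations of level $24$. Suppose that admissible virtual representations $\rho_q$ of level $24q$ have the same character as $\rho\otimes\Pi_q$ on all non-hyperbolic elements. Then*
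$$\dim S_w(\rho_q)=(q-1)\tfrac{w-1}{12}\operatorname{rank}\rho,$$
*and $\mathcal R(\rho_q)^{1/(q-1)}$ is independent of $q$ up to units.*

*Proof.* Twist $\rho_q-\rho\otimes\Pi_q$ by $\nu_\eta^{-2w}$ to obtain a class function $\chi$ on $\mathsf G=\mathrm{SL}_2(\mathbb Z/24q)/\pm1$. Artin's formula is
$$\chi=\sum_{C\text{ cyclic}}[\mathsf G:C]^{-1}\operatorname{Ind}_C^{\mathsf G}\big(\chi\cdot1_{\text{generators of }C}\big).$$
Each function in parentheses is a rational combination of characters of $C$. It vanishes at the identity and on the stabilizers of the ends of the orbifold attached to $C$. So a multiple of it is a difference of two sums of characters with equally many terms and equal restrictions to each stabilizer. By (1) and Lemma 2.1, we may therefore replace $\rho_q$ by $\rho\otimes\Pi_q$.

By Artin induction we may also assume that $\rho$ comes from one orbifold $Y$. Let $Y_q$ be its $\Gamma_0(q)$-cover, of degree $q+1$. Since $q\equiv1\pmod{24}$, each end of $Y$ has exactly two ends above it, both of its own type. Now (1) gives the dimension. For the last claim, apply Lemma 2.1 to
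$$(q'-1)Y_q\sqcup2(q-1)Y\quad\text{and}\quad(q-1)Y_{q'}\sqcup2(q'-1)Y.\qquad∎$$

## 3. A Shimura correspondence for closed geodesics

For $\epsilon=\pm1$, let $\rho^\epsilon$ be the Weil representation of $(\mathbb Z/2,\epsilon r^2/4)$. For $s=\pm1$, put $J_s=\{r\in\mathbb F_{q^2}:r^q=sr\}$. Let $\Omega_s=\Omega_s^{\rm ev}\oplus\Omega_s^{\rm odd}$ be the Weil representation of $\mathrm{SL}_2(\mathbb F_q)$ attached to the form $r^2$ on $J_s$. The standard character formula gives
$$(\Omega_++\Omega_-)(\gamma)=2\Big(\frac{\operatorname{tr}\gamma-2}{q}\Big)+2q\cdot1_{\gamma\equiv1\ (q)}.\tag{4}$$
The even and odd parts have characters $\frac12(\Omega_s(\gamma)\pm\Omega_s(-\gamma))$. In weight $k+\frac32$, consider
$$R_q^+=\rho^{\sigma}\otimes(\Omega_+^{\rm ev}+\Omega_-^{\rm ev}-2),\qquad R_q^-=\rho^{-\sigma}\otimes(\Omega_+^{\rm odd}+\Omega_-^{\rm odd}).$$

By (3) and (4), the two bracketed characters vanish on elliptic elements, as does $\Pi_q$, and they agree with $\Pi_q$ on unipotent elements. So on non-hyperbolic elements,
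$$R_q^+=\rho^\sigma\otimes\Pi_q,\qquad R_q^-=\rho^{-\sigma}\otimes\xi\otimes\Pi_q.$$
Here $\xi$ is the function on $\mathrm{SL}_2(\mathbb F_3)$ equal to $\pm1$ on $\pm$unipotent elements and to $0$ elsewhere. It is a rational combination of odd characters.

Thus Proposition 2.2 applies. In particular,
$$\dim S_{k+3/2}(R_q^-)=\dim S^{\rm new}_{2k+2}(\Gamma_0(q))=n_q:=(q-1)(2k+1)/12.\tag{5}$$

**Proposition 3.1.** *We have $Z(R_q^+,u)\,Z(R_q^-,u)=Z(\Pi_q,2u-\frac12)$.*

*Proof.* Put $\mathcal A=\mathcal A_{R_q^+}+\mathcal A_{R_q^-}$. Since $N_{m^2-2}=N_m^2$ and $m=N_m^{1/2}+N_m^{-1/2}$, it suffices to show that
$$\mathcal A(m^2-2)=2m\,\mathcal A_{\Pi_q}(m),\qquad \mathcal A(t)=0\ \text{ if $t+2$ is not a square}.\tag{6}$$

*The character of $\rho^+$.* Let $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ have trace $t$, and put $M=t+2$. The map $\gamma\mapsto Q_\gamma=[c,a-d,-b]$ identifies conjugacy classes of trace $t$ with classes of forms of discriminant $\Delta=M(M-4)$. We claim that
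$$\operatorname{tr}\rho^+(\tilde\gamma)=M^{-3/2}\sum_{x,y\bmod M}\mathbf e(-Q_\gamma(x,y)/M).\tag{7}$$
Replacing $\gamma$ by its inverse, we may assume $c>0$. By [Sh, Prop. 1.6], the trace is
$$\frac{\mathbf e(-1/8)}{c\sqrt{2c}}\sum_{h\bmod 2c}\ \sum_{y\bmod c}\mathbf e\Big(\frac{Mh^2+4(a+1)hy+4ay^2}{4c}\Big).$$
Reciprocity for the Gauss sum in $h$ turns this into
$$c^{-1}M^{-1/2}\sum_{y\bmod c}\ \sum_{x\bmod M}\mathbf e(-Q_\gamma(x,y)/M).$$
The inner sum has periods $c$ and $M$ in $y$, which gives (7).

Let $\beta(Q)$ be the real part of the right side of (7) for a form $Q$. Since $\rho^-=\overline{\rho^+}$,
$$\mathcal A(t)=\sum_{\operatorname{tr}\gamma=t}l(\gamma)\,\beta(Q_\gamma)\,\Psi(\gamma),\qquad \Psi=\Omega_++\Omega_--2.$$
By (4), $\Psi(\gamma)$ depends only on $t$ and on whether $q$ divides the content $f$ of $Q_\gamma$.

*Genus theory.* The representation $\rho^+$ is defined over $\mathbb Q(i)$. Galois conjugation of (7) therefore gives $\beta(nQ)=\chi_M(n)\beta(Q)$ for $n$ prime to $2M$, where $\chi_M$ is the character of $\mathbb Q(\sqrt M)$.

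Let $Q_0$ be the principal form of discriminant $\Delta/f^2$. A primitive form of this discriminant representing such an $n$ is equivalent to $nQ_0$ under $\mathrm{GL}_2(\mathbb Z/M)$. So the sum of $\beta$ over the classes of content $f$ vanishes unless $\chi_M$ is trivial on the kernel of $\chi_\Delta$. This requires $M$ or $M-4$ to be a square. In those cases $\beta=\beta(fQ_0)$ on all classes of content $f$.

Write $\Delta/f^2=\Delta_0n^2$ with $\Delta_0$ fundamental. By the class number formula, the sum of $l(\gamma)$ over these classes is $c(\Delta_0)\prod_{\ell^i\|n}b_\ell(i)$, where
$$b_\ell(0)=1,\qquad b_\ell(i)=\ell^i-\chi_{\Delta_0}(\ell)\ell^{i-1}\quad(i\ge1).$$

*The case $M-4=m^2$.* If $q\nmid m$, then $\Psi=0$. Suppose $q^e\|m$ with $e\ge1$. Then $\chi_M(q)=\chi_{\Delta_0}(q)=1$, so $\beta$ is independent of $j=v_q(f)$. The sum over $j$ contributes the factor
$$2\sum_{j=0}^e b_q(e-j)\,(q\cdot1_{j>0}-1)=2(q\cdot q^{e-1}-q^e)=0.$$

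*The case $M=m^2$.* Now $t-2=m^2-4$. By (3) and (4), if $q\nmid m^2-4$, then $\Psi$ is twice the constant value of $\Pi_q$ in trace $m$. If $q\mid m^2-4$, then $q\nmid m$, and $\Psi$ and $2\Pi_q$ are the same function of the content. It remains to compare the local factors at primes $\ell^e\|m$ with $e\geq1$.

Put $j=v_\ell(f)$. Completing the square in $Q_0$ and evaluating the Gauss sums gives $\beta(fQ_0)=\prod_{\ell\mid m}\beta_\ell(j)$, with the following values.

- For odd $\ell$, the two sums have moduli $\ell^{2e-j}$ and $\ell^j$, and $\beta_\ell(j)=\chi_{\Delta_0}(\ell)^j$.
- For $\ell=2$ and $e\ge2$, we have $Q_0=x^2-2^{2e-2j}uy^2$ with $u\equiv3\pmod4$. The normalized sum is $1\pm i$ for $j=0$, zero for $j=1$, and $\pm2i$ for $j\ge2$. Since $\chi_{\Delta_0}(2)=0$, again $\beta_2(j)=\chi_{\Delta_0}(2)^j$.
- For $\ell=2$ and $e=1$, we get $\beta_2(j)=1,0,2$ for $j=0$, $j=1$, $j\ge2$ respectively.

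In the first two cases, $\ell$ does not divide the conductor of $m^2-4$, and $\sum_{j=0}^e\beta_\ell(j)b_\ell(e-j)=\ell^e$ by telescoping.

In the third case, the conductors of $\Delta$ and $m^2-4$ have $2$-adic valuations $E$ and $E-1$, with $E\ge2$. Then
$$b_2(E)+2\sum_{i\le E-2}b_2(i)=2\sum_{i\le E-1}b_2(i).$$
So each local factor is $\ell^e$ times the corresponding factor of $\mathcal A_{\Pi_q}(m)$. This proves (6). ∎

Take $u=\frac k2+\frac34$, so that $2u-\frac12=k+1$. Propositions 2.2 and 3.1 give the following.

**Corollary 3.2.** *With $\Pi_q$ taken in weight $2k+2$, put*
$$\Xi_q=\frac{\operatorname{Gr}(\Pi_q)}{\operatorname{Gr}(R_q^+)\operatorname{Gr}(R_q^-)}.$$
*Then $\Xi_q\sim\Xi_{73}^{(q-1)/72}$.*

## 4. Theta series of supersingular curves

### 4.1. Forms of half-integral weight

Let $\mathcal H(\epsilon,s)$ be the module of cusp forms of weight $k+\frac32$ for $\rho^\epsilon\otimes\Omega_s$ with coefficients in $\mathbb Z_{(p)}$. It is a full lattice by [Mc]. Its elements are written
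$$h=\sum c_h(D,r)\,\mathbf e(|D|\tau/4q)\,\mathfrak e_{(D\bmod2,\ r)},$$
where $D\equiv0,1\pmod4$ has sign $\epsilon$, and $r\in J_s$ satisfies $r^2=D$. They are even in $r$ if $\epsilon=\sigma$, and odd otherwise.

Fix a place of $\overline{\mathbb Q}\subset\mathbb C$ above $q$. Put $c_h(D)=c_h(D,\sqrt D)$, using the principal square root. Let $\mathcal D(\epsilon,s)$ consist of the $d\in\mathcal D$ of sign $\epsilon$ with $\chi_d(q)=s$. Put
$$\mathcal H^\pm=\mathcal H(\pm\sigma,1)\oplus\mathcal H(\pm\sigma,-1).$$
For $\ell\nmid2q$, the self-adjoint Hecke operator $T_\ell$ of [BS] replaces $c(D,r)$ by
$$c(\ell^2D,\ell r)+\ell^k\Big(\frac D\ell\Big)c(D,r)+\ell^{2k+1}c(D/\ell^2,r/\ell).\tag{8}$$

**Lemma 4.1.** *If $0\ne h\in\mathcal H(\epsilon,s)\otimes\overline{\mathbb F}_p$ and $m\ge1$, then $c_h(D)\ne0$ for some $D$ prime to $2pqm$.*

*Proof.* By the $q$-expansion principle, applied after multiplication by $\eta$, the linear forms annihilating $h$ form a subrepresentation. The even and odd parts of $\rho^\epsilon\otimes\Omega_s$ remain irreducible modulo $p$, since their images have order prime to $p$. So a component $f$ of $h$ with $D$ odd and $r\ne0$ is nonzero.

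For each prime $\ell\mid m$ with $\ell\nmid2pq$ in turn, delete from $f$ the terms with $\ell\mid D$. This raises the level only at $\ell$. The result is nonzero. Otherwise $f^2$ would be invariant under $\mathrm{SL}_2(\mathbb Z_\ell)$ and $\left(\begin{smallmatrix}1&1/\ell\\0&1\end{smallmatrix}\right)$, hence under $\mathrm{SL}_2(\mathbb Q_\ell)$. That is impossible, because $\operatorname{diag}(\ell^a,\ell^{-a})$ changes the order of vanishing at infinity.

Finally, if all remaining exponents were divisible by $p$, the theta operator would kill $f^2$. But $f^2$ has weight $2k+3\le p-2$, where that operator is injective [Ka]. ∎

We recall Kohnen's theory [K1]. The map $h\mapsto\sum_\mu h_\mu(4q\tau)$ identifies $\mathcal H(\sigma,s)\otimes\mathbb C$ with the $s$-eigenspace of Kohnen's hermitian involution $w_q$ on the plus space of level $4q$. The new part has a basis of eigenforms $h_g^+$, indexed by the newforms $g$ of level $q$ and weight $2k+2$. If $g|W_q=sg$, then $h_g^+\in\mathcal H(\sigma,s)\otimes\mathbb C$.

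The old part is spanned by the forms $f$ in the plus space of level $4$ and the forms
$$f|w_q=q^{-k}f|(T(q^2)-U(q^2)).\tag{9}$$
The plus space of level $4$ is Hecke-isomorphic to $S_{2k+2}(\mathrm{SL}_2(\mathbb Z))$. Let $\mathcal H^+_{\rm new}\subset\mathcal H^+$ be the sublattice of new forms.

### 4.2. The theta lift

For a supersingular elliptic curve $E/\overline{\mathbb F}_q$, let $\Lambda_E$ be the lattice of trace-zero elements of $\mathbb Z+2\operatorname{End}E$. Note that $\operatorname{Aut}E=\{\pm1\}$, since $q\equiv1\pmod{12}$.

Let $\mathcal M$ be the module of families $\phi=(\phi_E)$, where $\phi_E$ is a homogeneous harmonic polynomial of degree $k$ on $\Lambda_E\otimes\mathbb Z_{(p)}$. The norm forms induce an inner product on $\mathcal M$, which is unimodular because $p>2k+1$. By Eichler's correspondence, $\mathcal M\otimes\mathbb C$ is Hecke-isomorphic to $S_{2k+2}^{\rm new}(\Gamma_0(q))$.

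For an odd prime $\ell\ne q$ and $x\in\Lambda_E$, the Weil pairing defines a binary form $Q_x$ on $E[\ell]$ by $e_\ell(v,xv)=\mathbf e(2Q_x(v)/\ell)$. We choose its sign so that, over $\mathbb C$, the endomorphism $\sqrt D$ gives a positive definite form.

Let $d\in\mathcal D(\epsilon,s)$ divide the integer $x^2$. Let $\chi_d(x)$ be the product over $\ell\mid d$ of the Legendre symbol of a nonzero value of $Q_x$, with factor $0$ if $Q_x=0$. Define $\theta_d\phi$ by its coefficients
$$c(D,r)=\sum_E\ \sum_{\substack{x\in\Lambda_E,\ x^2=dD\\ \operatorname{Lie}(x)=r\sqrt d}}\chi_d(x)\,\phi_E(x).$$

This is the vector-valued version of the twisted theta series of Gross, Mao–Rodriguez-Villegas–Tornaría and Sirolli–Tornaría [ST]. It lies in $\mathcal H(-\epsilon,-s)$. Indeed, $(\Lambda_E,-x^2/4q|d|)$ is dual to an even lattice with discriminant group
$$(\mathbb Z/2\times J_{-s})\oplus\Lambda_E/d\Lambda_E,$$
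and the genus character is an invariant vector in the Weil representation of the second summand. This is the local content of [AS, Prop. 6.1]. By Eichler's commutation relation, $\theta_d$ commutes with $T_\ell$ for $\ell\nmid2qd$.

Let $d'\in\mathcal D(-\epsilon,-s)$. Deuring's lifting theorem gives
$$c_{\theta_d\phi}(d')=P_\phi(d,d'):=\sum_Q\chi_d(Q)\,\phi_{\bar E_Q}(\sqrt{dd'}),\tag{10}$$
where $Q$ runs over the positive definite classes of discriminant $dd'$. For these forms $\chi_d(Q)=\chi_{d'}(Q)$; both vanish if $Q$ is imprimitive. Hence $P_\phi(d,d')=P_\phi(d',d)$, whether or not $d$ and $d'$ are coprime.

In the next two formulas, $C_1,C_2>0$ depend only on $k$. The letter $u$ denotes a product of half-integral powers of $2,3,q,q-1,q+1$.

Let $\phi_g\ne0$ correspond to a newform $g$ with $g|W_q=sg$. Let $d\in\mathcal D(\sigma,s)$ and $d'\in\mathcal D(-\sigma,-s)$ be coprime. The Gross–Waldspurger formula ([CST, Thm. 1.8], [ST]) is
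$$\frac{|P_{\phi_g}(d,d')|^2}{\langle\phi_g,\phi_g\rangle}=uC_1|dd'|^{k+\frac12}\frac{L(g,\chi_d,k+1)L(g,\chi_{d'},k+1)}{\langle g,g\rangle}.\tag{11}$$

Both root numbers are $+1$. By [FH] we can choose $d,d'$, prime to any given integer, so that (11) is nonzero. So every $g$ occurs in $\mathcal H^-\otimes\mathbb C$. By (5), this space has a basis $h_g^-\in\mathcal H(-\sigma,-s)\otimes\mathbb C$ indexed by the newforms. Choosing $d$ prime to $\ell$ shows that $T_\ell h_g^-=a_\ell(g)h_g^-$ for every $\ell\nmid2q$.

For $d\in\mathcal D(\pm\sigma,\pm s)$, the formulas of Kohnen [K2, Cor. 1] and Baruch–Mao [BM, Thm. 10.1] give
$$\frac{|c_{h_g^\pm}(d)|^2}{\langle h_g^\pm,h_g^\pm\rangle}=uC_2|d|^{k+\frac12}\frac{L(g,\chi_d,k+1)}{\langle g,g\rangle}.\tag{12}$$
For the minus sign, apply [BM] to $\sum_\mu\psi(\mu)h^-_{g,\mu}(4q\tau)$, where $\psi$ is an odd character modulo $q$ and $J_{-s}$ is identified with $\mathbb F_q$. This is their eigenform in the plus space of level $4q^2$. By Schur orthogonality, passing between scalar and vector-valued norms changes only $u$.

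### 4.3. The determinant

Let $\mathbb T^{\rm new}$ be the Hecke algebra over $\mathbb Z_{(p)}$ of the new lattice $S_{\rm new}\subset S_{2k+2}(\Gamma_0(q))$. It is dual to $S_{\rm new}$. The operators $(q+1)U_q$ and $T_\ell$, for $\ell\ne p,q$, are traces of Galois elements. By Chebotarev's theorem we may therefore omit $U_q$ and finitely many $T_\ell$ with $\ell\neq p$ from its generators. In particular, $\mathbb T^{\rm new}$ acts on $\mathcal M$, $\mathcal H^+_{\rm new}$ and $\mathcal H^-$.

**Proposition 4.2.** *Suppose that $\mathcal M=\mathbb T^{\rm new}\phi$. There is a Hecke-linear map $\Theta:(\mathcal H^+_{\rm new})^\vee\to\mathcal H^-$ sending the functional $c(d)$ to $\theta_d\phi$ for every $d\in\mathcal D(\sigma,\pm1)$. With $C=C_1/C_2^2$,*
$$(\det\Theta)^2\sim C^{n_q}\frac{\operatorname{Gr}(S_{\rm new})}{\operatorname{Gr}(\mathcal H^+_{\rm new})\operatorname{Gr}(\mathcal H^-)}.\tag{13}$$

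*Proof.* Write $\phi=\sum_g\phi_g$. By multiplicity one, $P_{\phi_g}(d,d')$ is proportional to $c_{h_g^-}(d')$ for fixed $d$. By symmetry it is proportional to $c_{h_g^+}(d)$ for fixed $d'$. So
$$P_{\phi_g}(d,d')=\gamma_g\,c_{h_g^+}(d)\,c_{h_g^-}(d')$$
for a constant $\gamma_g$. Put $\Theta(a)=\sum_g\gamma_g\,a(h_g^+)\,h_g^-$. This map is Hecke-linear and sends $c(d)$ to $\theta_d\phi$. By Lemma 4.1 and (8), the $c(d)$ generate $(\mathcal H^+_{\rm new})^\vee$ over the Hecke algebra. So $\Theta$ is integral.

Apply (11) and (12) to one pair $d,d'$ with nonzero $L$-values. This gives
$$|\gamma_g|^2\langle h_g^+,h_g^+\rangle\langle h_g^-,h_g^-\rangle=uC\,\langle g,g\rangle\langle\phi_g,\phi_g\rangle.$$
The product over $g$ of the left side is $(\det\Theta)^2\operatorname{Gr}(\mathcal H^+_{\rm new})\operatorname{Gr}(\mathcal H^-)$. If $\delta$ is the discriminant of $\mathbb T^{\rm new}$, then
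$$\prod_g\langle g,g\rangle\sim\delta\operatorname{Gr}(S_{\rm new}),\qquad \delta\prod_g\langle\phi_g,\phi_g\rangle\sim\operatorname{Gr}(\mathcal M)\sim1.$$
This proves (13). ∎

Over $\mathbb Q$ the module $\mathcal M$ is always cyclic. The same computation then shows that the right side of (13), formed with rational bases, is a nonzero algebraic number.

We now account for old forms. Put
$$\mathcal E=\det\big((q+1)^2-q^{-2k}T_q^2\mid S_{2k+2}(\mathrm{SL}_2(\mathbb Z))\big)\ne0 .$$
For a level one eigenform $f$, we have at level $q$
$$\langle f|W_q,f\rangle=\frac{q^{-k}a_q(f)}{q+1}\langle f,f\rangle .$$
The same formula holds for $w_q$ in half-integral weight. Indeed, (9) uses $q$ of the $q^2+q$ cosets of $T(q^2)$, and all cosets contribute equally to the inner product.

In each weight, consider the lattice spanned by the integral forms of lowest level and their images under the involution. Up to units, its Gram determinant is $\mathcal E$ times the square of the Gram determinant at the lowest level. It has finite index in the orthogonal projection of the full lattice onto the old space. Call this index $I_S$ in weight $2k+2$, and $I_H$ for $\mathcal H^+$. Then
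$$\operatorname{Gr}(\Pi_q)\sim\operatorname{Gr}(S_{\rm new})\,\mathcal E/I_S^2,\qquad \operatorname{Gr}(R_q^+)\sim\operatorname{Gr}(\mathcal H^+_{\rm new})\,\mathcal E/I_H^2 .$$

In particular $C^{n_{73}}\Xi_{73}$, formed with $\mathbb Z$-bases, is a nonzero algebraic number depending only on $k$. We exclude the finitely many $p$ at which it is not a unit. By Corollary 3.2, $C^{n_q}\Xi_q\sim1$ **for every $q$** allowed by our conventions. So (13) becomes
$$\det\Theta\sim I_S/I_H.\tag{14}$$

## 5. Level raising

Let $\mathbb T_1$ be the Hecke algebra of level one over $\mathbb Z_p$. After excluding finitely many $p$, we may assume that $p\nmid d_0$ and that $\mathbb T_1$ is étale. By Ribet [Ri], we may also assume that the Galois image contains $\mathrm{SL}_2(\mathbb T_1)$. Then $\mathcal O$ is a factor of $\mathbb T_1$, with residue field $\mathbb F=\mathcal O/p$.

By Chebotarev's theorem, choose a prime $q\equiv1\pmod{24d_0}$ such that:

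- $q$ is a primitive root modulo $p$;
- $q+1+q^{-k}a_q$ has valuation exactly one in $\mathcal O$;
- $T_q\equiv0\pmod p$ in the other factors of $\mathbb T_1$.

Then $\chi_{d_0}(q)=1$ and $\mathcal E\sim|\mathbb F|$. The roots of $X^2-a_qX+q^{2k+1}$ in $\mathcal O$ are $\alpha\equiv-q^k$ and $\beta\equiv-q^{k+1}$, and $\alpha+q^k$ has valuation one.

Let $\mathcal F$ be the sheaf $\operatorname{Sym}^{2k}R^1\pi_*\mathbb Z_p(k)$, extended over the cusps by direct image. As usual it is defined by adding level $3$ and taking invariants. Put
$$H(N)=H^1(X_0(N)_{\overline{\mathbb Q}},\mathcal F(1)),$$
so that $T$ is the $\mathcal O$-component of $H(1)$. Since $0<2k<p$, the groups $H^0$ and $H^2$ vanish, also modulo $p$, and Poincaré duality is perfect.

The stalk of $\mathcal F$ at a supersingular $E$ is identified with the harmonic polynomials on $\Lambda_E\otimes\mathbb Z_p$ by $v\mapsto(x\mapsto\langle v,x^k\rangle)$. In cohomological statements we extend the scalars of all lattices to $\mathbb Z_p$.

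The geometric special fibre $\bar X$ of $X_0(q)$ consists of two $j$-lines meeting at the supersingular points. Vanishing cycles and normalization give exact sequences
$$0\to H^1(\bar X,\mathcal F(1))\to H(q)\to\mathcal M\to0,\tag{15}$$
$$0\to\mathcal M(1)\to H^1(\bar X,\mathcal F(1))\to H(1)^2\to0.\tag{16}$$
If $F$ is an arithmetic Frobenius element at $q$, then $F^2$ acts trivially on $\mathcal M$.

Let $\mathbb T$ be the full Hecke algebra of level $q$ over $\mathbb Z_p$. We use the theorem of Faltings–Jordan [FJ, Thm. 2.1]: when $p$ exceeds the weight, and a maximal ideal $\mathfrak n$ has irreducible residual representation, $\mathbb T_{\mathfrak n}$ is Gorenstein and $H(q)_{\mathfrak n}$ is free of rank two over it.

**Lemma 5.1.** *The module $\mathcal M$ is cyclic over $\mathbb T^{\rm new}$.*

*Proof.* Suppose a newform of level $q$ had reducible residual representation. Since $p>2k+2$, its semisimplification would be $1\oplus\chi_{\rm cyc}^{2k+1}$. The Steinberg condition at $q$ would force $q^{2k+1}\equiv q^{\pm1}$. This is impossible for a primitive root.

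So $H(q)/\mathfrak n$ has dimension two for every new $\mathfrak n$, and $F^2$ has determinant $q^2\not\equiv1$ on it. By (15), $\mathcal M/\mathfrak n$ is a quotient on which $F^2=1$. It therefore has dimension at most one, and Nakayama's lemma applies. ∎

Let $\mathfrak m_0$ be the maximal ideal attached to $(G,\mathfrak p)$ in the algebra generated by the $T_\ell$ with $\ell\nmid2qd_0$. Let $A$ be the completion of $\mathbb T^{\rm new}$ at $\mathfrak m_0$. Since $a_q\equiv-q^k(q+1)$, the level-raising theorem [Di] gives $A\ne0$. Comparing traces at $q$ shows that $U_q=-q^k$ in $A$.

Let $\mathfrak m\subset\mathbb T$ be the maximal ideal containing $\mathfrak m_0$ and $U_q+q^k$. The local ring $\mathbb T_{\mathfrak m}$ embeds in $\mathcal O\times A$ and surjects onto both factors. On the first factor $U_q$ acts by $\alpha$.

**Lemma 5.2.** *The kernel of $\mathbb T_{\mathfrak m}\to A$ is generated by $(p,0)$, and $A$ is a discrete valuation ring.*

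*Proof.* The kernel contains $U_q+q^k=(\alpha+q^k,0)$. It does not contain the idempotent $(1,0)$. This proves the first claim.

The annihilator of the kernel is therefore $0\times\mathfrak m_A$, where $\mathfrak m_A$ is the maximal ideal of $A$. By the Gorenstein property, this annihilator is isomorphic to $\operatorname{Hom}(A,\mathbb Z_p)$. Hence $\operatorname{End}_A(\mathfrak m_A)=A$. The fractional ideal $(A:\mathfrak m_A)$ strictly contains $A$, so it does not preserve $\mathfrak m_A$. Thus $(A:\mathfrak m_A)\mathfrak m_A=A$, and $\mathfrak m_A$ is principal. ∎

Let $X^{\rm ord}$ be the complement of the supersingular points in the $j$-line over $\overline{\mathbb F}_q$. The Gysin sequence
$$0\to H(1)\to H^1(X^{\rm ord},\mathcal F(1))\to\mathcal M\to0\tag{17}$$
gives a Hecke-linear Abel–Jacobi map
$$\Phi:\mathcal M\to H^1(\mathbb F_{q^2},T)=T/(F^2-1)T\cong\mathbb F.$$
The last isomorphism holds because $F$ has eigenvalues $q^{-k}\alpha$ and $q^{-k}\beta$ on $T$.

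**Lemma 5.3.** *The map $\Phi$ is nonzero.*

*Proof.* Otherwise (17) splits at $\mathfrak m_0$ as a sequence of $F^2$-modules. So does its dual,
$$0\to\mathcal M(1)\to H^1_c(X^{\rm ord},\mathcal F(1))\to H(1)\to0.$$
Applying this to the two components of $\bar X$ splits (16) at $\mathfrak m_0$. The eigenvalues of $F^2$ are $q^2$ on $\mathcal M(1)$ and have absolute value $q$ on $H(1)$. So the projector onto the old part preserves the lattice $H^1(\bar X,\mathcal F(1))_{\mathfrak m_0}$.

Let $H'$ be the summand of $H(q)_{\mathfrak m}$ on which $F^2-q^2$ is topologically nilpotent. It is free of rank one over $\mathbb T_{\mathfrak m}$, and by (15) it lies in that lattice. The old projector commutes with $F$ and $\mathbb T$, so it preserves $H'$. It thus defines a nontrivial idempotent of the local ring $\mathbb T_{\mathfrak m}$, a contradiction. ∎

## 6. The theta lift is unimodular

We need the twisted Shintani lift of [AS, §6]; see also [GKZ, II.3–4]. Normalize it so that its coefficients are the sums
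$$\sum_Q\chi_{d_0}(Q)\int_{c_Q}f(z)\,Q(z,1)^k\,dz.$$
It maps $S_{2k+2}(\Gamma_0(q))$ to $\mathcal H(\sigma,1)\otimes\mathbb C$ and commutes with $T_\ell$ for $\ell\nmid2qd_0$.

Its coefficients are periods along integral cycles, possibly joining cusps. So it extends to a rational map on parabolic cohomology. At the non-Eisenstein ideal $\mathfrak m_0$, parabolic and compactly supported cohomology coincide. We obtain an integral map
$$\operatorname{Sh}:H(q)_{\mathfrak m_0}\to\mathcal H(\sigma,1)\otimes\mathbb Z_p.$$

The classes contributing to the $d_0$-th coefficient are represented by $[0,d_0,\mu]$ with $\mu\bmod d_0$. Up to sign, this coefficient is therefore
$$\lambda(f)=\sum_{\mu\bmod d_0}\chi_{d_0}(\mu)\int_{-\mu/d_0}^{i\infty}f(z)(d_0z+\mu)^k\,dz.$$
It is a nonzero multiple of $L(f,\chi_{d_0},k+1)$, with a factor independent of the level. For $f$ of level one, $\lambda(f|W_q)=\chi_{d_0}(q)\lambda(f)=\lambda(f)$.

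Since $\lambda(G)\neq0$, the functional $\lambda$ takes a unit value on $T$ for all but finitely many $\mathfrak p$. We exclude the remaining primes. This condition does not involve $q$.

**Theorem 6.1.** *The map $\Theta$ is an isomorphism, and so is $\theta_{d_0}:\mathcal M_{\mathfrak m_0}\to\mathcal H^-_{\mathfrak m_0}$.*

*Proof.* By Lemma 5.1, Proposition 4.2 and (14) apply.

Let $\iota(f_1,f_2)=f_1+f_2|W_q$ for forms $f_1,f_2$ of level one. The adjoint $\iota^*$ consists of trace maps and is integral. The old projection is $\iota(\iota^*\iota)^{-1}\iota^*$, and $\det\iota^*\iota=\mathcal E$. Hence $I_S\le|\mathbb F|$.

Choose $x\in T$ with $\lambda(x)$ a unit, and form the stabilization
$$y=x-q^{-k-1}(\beta x)|W_q\in H(q)_{\mathfrak m}.$$
Then $y\equiv x+x|W_q\pmod p$, so $\lambda(y)$ is a unit. The class $y$ is old, and $H(q)_{\mathfrak m}$ is free over $\mathbb T_{\mathfrak m}$. By Lemma 5.2, $y=(p,0)y'$ for some $y'\in H(q)_{\mathfrak m}$.

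The integral form $\operatorname{Sh}(y')$ has old projection $\operatorname{Sh}(y)/p$, whose $d_0$-th coefficient is not integral. So the finite Hecke module whose order is $I_H$ is nonzero at $\mathfrak m_0$. Hence $I_H\ge|\mathbb F|\ge I_S$. Since $\det\Theta$ is integral, (14) forces it to be a unit.

Next consider $f=\operatorname{Sh}(y-py')$. This form is new and congruent to $\operatorname{Sh}(y)$ modulo $p$. Thus $\mathfrak m_0$ kills $f$ modulo $p$, while $c_f(d_0)$ is a unit. It follows that $c(d_0)\notin\mathfrak m_0(\mathcal H^+_{\rm new})^\vee$.

The module $(\mathcal H^+_{\rm new})^\vee_{\mathfrak m_0}$ is torsion-free of rank one over the discrete valuation ring $A$. So $c(d_0)$ generates it. Therefore $\theta_{d_0}\phi=\Theta(c(d_0))$ generates $\mathcal H^-_{\mathfrak m_0}$. Both $\mathcal M_{\mathfrak m_0}$ and $\mathcal H^-_{\mathfrak m_0}$ are free of rank one over $A$, which proves the second claim. ∎

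## 7. Proofs of the main theorems

**Proof of Theorem B.** By Lemma 5.3 and self-duality, $\Phi=\langle\,\cdot\,,\bar\phi\rangle$ for a nonzero $\bar\phi\in\mathcal M_{\mathfrak m_0}\otimes\mathbb F$. This vector has the Hecke eigenvalues of $G$. Put
$$\bar h=\theta_{d_0}\bar\phi\in\mathcal H(-\sigma,-1)\otimes\mathbb F.$$
It is nonzero by Theorem 6.1. The map $\theta_{d_0}$ sends each $\phi_g$ to a multiple of $h_g^-$, so it commutes with every $T_\ell$ for $\ell\nmid2q$. Hence $\bar h$ has the asserted eigenvalues.

Let $d\in\mathcal D(-\sigma,-1)$ be prime to $d_0$. The prime $q$ is inert in $K=\mathbb Q(\sqrt{dd_0})$, so the prime above it splits completely in the Hilbert class field.

The Abel–Jacobi class of a cycle supported in fibres is computed by the Gysin sequence on the modular curve [N2, II.2], and this construction commutes with good reduction. The fibre class of $\mathcal Z_Q$ is a fixed unit times $x^k$, where $x=\sqrt{dd_0}\in\Lambda_{\bar E_Q}$. By (10), the localization of $z_d$ in $H^1(\mathbb F_{q^2},T)\cong\mathbb F$ is therefore a unit times
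$$\sum_Q\chi_{d_0}(Q)\,\bar\phi_{\bar E_Q}(\sqrt{dd_0})=c_{\bar h}(d).$$
This group injects into $H^1(K_q,T/p)$, and the theorem follows. ∎

**Proof of Theorem A.** Let $m\ge1$. By Lemma 4.1, $c_{\bar h}(D)\ne0$ for some $D$ prime to $2pqd_0m$. Write $D=dn^2$ with $d\in\mathcal D$. Since $\bar h$ is an eigenform, (8) gives $c_{\bar h}(d)\ne0$. Also $d\ne1$, because $\chi_d(q)=-1$. Varying $m$, we obtain infinitely many pairwise coprime $d$, prime to $pd_0$, with $z_d\not\equiv0\pmod{\mathfrak p}$. This proves (1).

Part (2) is Kolyvagin's descent. Fix such a $d$, and put $\bar T=(T/p)\otimes\chi_d$. The Selmer group $\operatorname{Sel}(\mathbb Q,\bar T)$ is the plus eigenspace of complex conjugation on $\operatorname{Sel}(K,\bar T)$.

The character $\chi_d$ is unramified over $K$. So Nekovář's derivative classes over the Hilbert class field [N1, §§6–12] can be summed against it; see also [CH, §7]. This gives classes $z(n)\in H^1(K,\bar T)$, indexed by squarefree products $n$ of Kolyvagin primes, with $z(1)$ a unit multiple of $z_d \bmod\mathfrak p$. We use their standard properties.

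- The class $z(n)$ has sign $(-1)^{\#\{\ell\mid n\}}$ and satisfies the Selmer conditions outside $n$. At $p$ this uses Fontaine–Laffaille theory, which applies because $p\nmid dd_0$.
- For $\ell\mid n$, the class $z(n)$ is ramified at $\ell$ if and only if $z(n/\ell)$ is nonzero at $\ell$.
- At a Kolyvagin prime, the unramified and singular parts of each eigenspace are lines, dual under the Tate pairing.
- A nonzero eigenclass is nonzero at infinitely many Kolyvagin primes. The same holds simultaneously for two such classes of opposite signs. This follows from Chebotarev's theorem and the large Galois image.

Choose $\ell$ at which $z(1)$ is nonzero. Then $z(\ell)\ne0$. If $\dim_{\mathbb F}\operatorname{Sel}(\mathbb Q,\bar T)>1$, this group contains a class $c\ne0$ vanishing at $\ell$. Choose $\ell'\ne\ell$ at which both $c$ and $z(\ell)$ are nonzero. The sum
$$\sum_v\langle c,z(\ell\ell')\rangle_v$$
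then has exactly one nonzero term, at $\ell'$. This contradicts global reciprocity. So $\operatorname{Sel}(\mathbb Q,\bar T)$ has dimension one.

Since $\bar T$ is irreducible, $H^1_f(\mathbb Q,T\otimes\chi_d)$ is torsion-free, and its reduction modulo $p$ injects into $\operatorname{Sel}(\mathbb Q,\bar T)$. Hence it is free of rank one on $z_d$.

Finally, the Selmer group of $T\otimes\chi_d\otimes\mathbb Q_p/\mathbb Z_p$ has $\mathcal O$-corank one, and its $p$-torsion is $\operatorname{Sel}(\mathbb Q,\bar T)$. It is therefore divisible, so the Tate–Shafarevich group vanishes. ∎
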